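\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\M{\mathcal M}
\def\B{\mathcal B}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\cA{\mathcal A}
\def\e{\varepsilon}
\def\Id{\mathrm{Id}}
\def\tr{\operatorname{tr}}
\def\rank{\operatorname{rank}}
\def\Hol{\text{\rm H\"older}}

\begin{document}

\title[Periodic data of nonlinear Anosov diffeomorphisms]
{On periodic data rigidity of nonlinear Anosov diffeomorphisms near irreducible automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
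Let $L$ be a hyperbolic automorphism of $\T^d$ with irreducible characteristic
polynomial. We show that every smooth diffeomorphism $f$ in a $C^{1+\alpha}$
neighborhood of $L$ is determined by the eigenvalues at its periodic points:
a topological conjugacy between $f$ and a smooth Anosov diffeomorphism $g$ that
matches these eigenvalues is a $C^{1+\Hol}$ diffeomorphism. Both maps may be
nonlinear, $g$ need not be close to $f$, and any number of eigenvalues of $L$
may have the same modulus. No such neighborhood exists if $L$ is reducible.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the extent to which an Anosov diffeomorphism is determined
by its periodic data. If a conjugacy between two Anosov diffeomorphisms is $C^1$,
then their return maps at corresponding periodic points have the same
eigenvalues. On $\T^2$ the converse holds, but de la Llave showed that it fails
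for certain skew products on $\T^4$ \cite{L1,L2}. The linear parts of these
examples have reducible characteristic polynomials. The basic question of the
local theory is whether reducibility is the only obstruction.

The question is now understood when one of the two maps is an automorphism $L$.
The main difficulty came from eigenvalues of equal modulus. On the corresponding
invariant distribution the derivative of a perturbation is only asymptotically
conformal, and the periodic data do not bound its distortion. Kalinin and
Sadovskaya \cite{KS09} overcame this for two-dimensional distributions and proved
rigidity of conformal automorphisms of $\T^4$. Gogolev, Kalinin, and Sadovskaya
\cite{GKS} then established local rigidity of irreducible $L$ with no three
eigenvalues of the same modulus, and DeWitt and Gogolev \cite{DG} made such results
global. Recently Wang \cite{W} removed the restriction on the moduli; see also
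\cite{KS26}.

Much less is known when both maps are nonlinear. In this case the exponents vary
from orbit to orbit, there are no invariant conformal structures to look for, and
the intermediate foliations are not linear for either map. The result closest to
ours is due to Gogolev.

\vskip.2cm
\cite{G} {\it Let $L$ be an irreducible hyperbolic automorphism with simple real
spectrum, and let $f$ and $g$ be $C^1$ close to $L$ and have the same periodic
data. If $f$ satisfies a transitivity assumption on its intermediate foliations,
then $f$ and $g$ are $C^{1+\Hol}$ conjugate.}
\vskip.2cm

\noindent
A version with $g$ far from $L$ is given in \cite{DG}. Further nonlinear results
concern $\T^3$ \cite{GG,MP}, codimension one \cite{GRH}, and neighborhoods of the
examples of de la Llave \cite{GLe}. Each of them restricts the dimension, the
spectrum of $L$, or the map $f$.

We prove rigidity of all maps $f$ near any irreducible $L$, with no assumption on
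the spectrum or on the foliations. As in \cite{G}, we move through the unstable
directions from the slowest to the fastest. The inductive step is different and
has three parts. First, the eigenvalues determine the composition factors of the
derivative cocycle on each asymptotically conformal distribution. Second, the
distributional derivatives of the normal form coordinates are eigenvectors of a
transfer operator. Counting these eigenvectors shows that on each irreducible factor
the coordinates of $f$ and $g$ agree. Third, what is left of the difference of the
coordinates is parallel along a nonlinear foliation, and a shearing argument shows
that such an object must be linear. This last part replaces the transitivity
assumption in \cite{G}.

The results are stated in Section \ref{results}. Section \ref{prelim} collects
the background, and Section \ref{proofs} contains the proofs.

\section{Statements of Results}\label{results}

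A toral automorphism is {\em irreducible} if its characteristic polynomial is
irreducible over $\mathbb Q$. We say that a conjugacy $h$, with $h\circ f=g\circ h$,
{\em matches eigenvalues} if $Df^n_p$ and $Dg^n_{h(p)}$ have the same
characteristic polynomial whenever $f^np=p$.

\begin{theorem}\label{main}
Let $L$ be an irreducible hyperbolic automorphism of $\T^d$ and let
$0<\alpha\le1$. There exists $\delta>0$ with the following property. Let $f$ be a
$C^\infty$ diffeomorphism of $\T^d$ which is $\delta$-close to $L$ in
$C^{1+\alpha}$, and let $g$ be any $C^\infty$ Anosov diffeomorphism of a closed
manifold $\M$. Then every topological conjugacy $h:\T^d\to\M$ between $f$ and $g$
that matches eigenvalues is a $C^{1+\Hol}$ diffeomorphism.
\end{theorem}

Nothing is assumed about Jordan forms; they agree as a consequence. The theorem
applies, for instance, near the companion matrix of $x^{2n}-x^n-1$, which has $n$
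unstable eigenvalues of one modulus and $n$ stable eigenvalues of one modulus.
This is the conformal situation of \cite{KS09} in an arbitrary even dimension,
with a nonlinear map in place of the automorphism. For $f=L$ we recover the global
theorem of \cite{W} for smooth $g$.

Together with the construction of de la Llave, the theorem answers the question
raised in the introduction.

\begin{corollary}\label{iff}
For a hyperbolic automorphism $L$ of $\T^d$ the following are equivalent.
\begin{enumerate}
\item $L$ is irreducible.
\item For all $C^\infty$ diffeomorphisms $f$ and $g$ in some $C^2$ neighborhood
of $L$, the conjugacy between $f$ and $g$ close to the identity is $C^1$ if and only if it
matches eigenvalues.
\end{enumerate}
\end{corollary}

\begin{remark}
Several of the earlier results hold in $C^1$ neighborhoods, whereas ours requires
a $C^{1+\alpha}$ neighborhood. This is needed in Proposition \ref{derivative}.
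We do not treat the case when both $f$ and $g$ are far from $L$.
\end{remark}

\section{Preliminaries}\label{prelim}

\subsection{The linear model}
Let $\R^d=E^s\oplus E^u$ be the hyperbolic splitting for $L$. We write
$E^u=E_1\oplus\dots\oplus E_k$, where $E_i$ corresponds to the eigenvalues of
modulus $\rho_i$ and $1<\rho_1<\dots<\rho_k$. The notation $E_{<i}$, $E_{\ge i}$,
etc.\ is used for partial sums. By irreducibility, the eigenvalues of $L$ are
simple and $L$ has no nontrivial proper invariant subtori. We choose an inner product in
which $L|_{E_i}$ is $\rho_i$ times an isometry and $L|_{E^s}$ is a contraction.

Let $h_f$ be the conjugacy from $L$ to $f$ close to the identity, and let
$h_g=h\circ h_f$. We use these maps to identify both phase spaces with $\T^d$.
Then $f$ and $g$ both become $L$, considered with two smooth structures, and $h$
becomes the identity. Sums of points and H\"older continuity always refer to the
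linear structure of $\T^d$. The letter $F$ stands for either $f$ or $g$.

All H\"older exponents below depend only on $L$ and $\alpha$, and so do the positive
constants denoted by $c$. After they are fixed we take a small $\e>0$, and then a
small $\delta$. Constants denoted by $C$ may depend on $f$, $g$, and other fixed
data. We often use the elementary fact that a limit of functions which converge
at the rate $e^{-cn}$, and whose $C^c$ norms are $O(e^{n/c})$, is H\"older with an
exponent depending only on $c$.

\subsection{Invariant splittings}
Since $h$ matches eigenvalues, the periodic Lyapunov exponents of both $f$ and $g$
tend to those of $L$ uniformly as $\delta\to0$. We use two results on H\"older
linear cocycles $D$ over a transitive subshift of finite type. They apply over $L$
by means of a Markov partition.

\vskip.2cm
\cite{K1} {\it If all periodic exponents of $D$ lie in $[a,b]$, then for each
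$\e>0$ there is $C$ such that $\|D^n_x\|\le Ce^{(b+\e)n}$ and
$\|(D^n_x)^{-1}\|\le Ce^{(-a+\e)n}$ for all $x$ and $n\ge0$.}
\vskip.2cm

\cite{DG} {\it Fix the subshift, a H\"older exponent, and numbers
$\lambda_1\ge\dots\ge\lambda_d$ with $\lambda_j>\lambda_{j+1}$. If the exponents
of $D$ at all periodic points are sufficiently close to
$\lambda_1,\dots,\lambda_d$, then $D$ has a dominated splitting of index $j$.}
\vskip.2cm

The first result, applied to the stable and unstable bundles, bounds the
contraction and expansion rates of $F$ in terms of $L$. Hence $h_F^{\pm1}$ are
H\"older with an exponent depending only on $L$. The two results then give an
invariant splitting $E^F_1\oplus\dots\oplus E^F_k$ of the unstable bundle of $F$
such that $\dim E^F_i=\dim E_i$ and
\begin{equation}\label{rates}
 \|DF^n|_{E^F_i}\|\le C\rho_i^{\,n}e^{\e|n|}\qquad\text{for all } n\in\Z .
\end{equation}
These bundles are H\"older with an exponent determined by the rates.

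For $f$ the splitting is a perturbation of the linear one, and the H\"older norms of
$h_f$ and $E^f_i$ are bounded uniformly in $f$. We identify $E^f_i$ with $E_i$ by
linear projection. By interpolation there is $\theta>0$ such that
\begin{equation}\label{small}
 Df|_{E^f_i}\to L|_{E_i}\quad\text{and}\quad
 \operatorname{Jac}(f|_{E^f_{<i}})\to|\det L|_{E_{<i}}|
 \quad\text{in $C^\theta$ as }\delta\to0 .
\end{equation}
We decrease $\theta$ when necessary up to the end of Section \ref{coordinates},
and keep it fixed afterwards.

\subsection{Normal forms}\label{normal}
For small $\e$, the estimates \eqref{rates} allow us to apply the theory of
non-stationary normal forms.

\vskip.2cm
\cite{GK,KS16,K2} {\it There are $C^\infty$ diffeomorphisms
$\cH_x=(\cH^1_x,\dots,\cH^k_x)$ from the unstable leaf of $x$ onto
$E^F_1(x)\oplus\dots\oplus E^F_k(x)$, with $\cH_x(x)=0$ and $D_x\cH_x=\Id$, which
depend continuously on $x$ in the $C^\infty$ topology on compact sets and have the
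following property. The maps $\cH_{Fx}\circ F\circ\cH_x^{-1}$, and
$\cH_y\circ\cH_x^{-1}$ for $y$ in the unstable leaf of $x$, are triangular: the
$j$-th component is an invertible linear function of the $j$-th variable plus a
polynomial in the variables $1,\dots,j-1$.}
\vskip.2cm

The level sets of $(\cH^1_x,\dots,\cH^{i-1}_x)$ are the leaves of the strong
unstable foliation $W^F_{\ge i}$ tangent to $E^F_{\ge i}$. We also write
$W^F_{>i}=W^F_{\ge i+1}$.

\subsection{Cocycles and holonomies}\label{cocycles}
Fix $i$ and put $\rho=\rho_i$. From now on a {\em cocycle} is a $\theta$-H\"older
automorphism $D$ of a $\theta$-H\"older vector bundle over $\T^d$ which covers $L$
and for which $\hat D=\rho^{-1}D$ satisfies $\|\hat D^n_x\|\le Ce^{\e|n|}$,
$n\in\Z$. We denote the bundle by the same letter. Our main examples are
\[
 A=Df|_{E^f_i}\qquad\text{and}\qquad B=Dg|_{E^g_i}.
\]
Subcocycles and morphisms are invariant subbundles and equivariant bundle maps of
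class $C^\theta$.

For small $\e$ every cocycle is fiber bunched, so it has stable and unstable
holonomies \cite{KS13}. For $y\in x+E^u$ the holonomy $H^u_{xy}$ is a linear
isomorphism from the fiber at $x$ to the fiber at $y$. It is characterized by
\[
 H^u_{yz}H^u_{xy}=H^u_{xz},\qquad H^u_{Lx,Ly}D_x=D_yH^u_{xy},\qquad
 \|H^u_{xy}-\Id\|\le C|x-y|^\theta,
\]
the last estimate being local. It is the exponentially convergent limit of
$D^n_{L^{-n}y}(D^n_{L^{-n}x})^{-1}$, and so it is jointly H\"older in $x$ and
$y-x$. The stable holonomy $H^s$ is similar. Holonomies preserve subcocycles and
commute with morphisms. Thus kernels, images, intersections, and quotients of
cocycles are again cocycles.

\section{Proofs}\label{proofs}

In Sections \ref{weak} and \ref{coordinates} we reduce Theorem \ref{main} to a
statement about normal form coordinates, Proposition \ref{step}. The three parts of
its proof are Propositions \ref{factors}, \ref{derivative}, and \ref{parallel}.
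They are combined in Section \ref{combine}.

\subsection{Weak foliations}\label{weak}
Results of the following kind appear in \cite{G,GKS,DG}. We include a proof since
$g$ is not a perturbation of $L$.

\begin{proposition}\label{weakprop}
Each set $x+E_{\le i}$ is a $C^1$ submanifold of the unstable leaf of $F$, tangent
to $E^F_{\le i}$. It meets each leaf of $W^F_{>i}$ in $x+E^u$ exactly once.
\end{proposition}

\begin{proof}
By uniform continuity, the endpoints of an unstable path of $F$-length $R$ differ
by a vector of norm at most $C(R+1)$. If the path is tangent to $E^F_{\le i}$, then
its $n$-th image has length $O(\rho_i^ne^{\e n})$, so this vector lies in
$E_{\le i}$. Hence such paths starting at $x$ stay in $W=x+E_{\le i}$.

Write $\cH_x=(p,q)$, where $p$ consists of the first $i$ components. On the set
$|p|,|q|\le r$ the distribution $E^F_{\le i}$ has slope less than $\omega(r)$,
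where $\omega(r)\to0$ as $r\to0$ uniformly in $x$. We approximate it by smooth
distributions and lift to them the radii of the ball $B_r=\{|p|\le r\}$. This gives
continuous maps $\sigma_n$ on $B_r$ with $p\circ\sigma_n=\Id$ and images in the cone
$|q|\le\omega(r)|p|$. Limits of the lifted radii are tangent to $E^F_{\le i}$.
Therefore the linear projections $\sigma_n':B_r\to W$ of $\sigma_n$ become
uniformly close to $\sigma_n$.

For large $n$ the map $p\circ\sigma'_n$ has degree one over $0$. By the product
formula for the degree, some component $\Omega_n$ of
$W\setminus\sigma'_n(\partial B_r)$ lies in $\sigma'_n(B_r)$ and contains a zero of
$p$. These zeros tend to $x$, while $\sigma_n'(\partial B_r)$ stays outside a ball
in $W$ centered at $x$ whose radius depends only on $r$. So $\Omega_n$ contains this
ball, and letting $n\to\infty$ we see that the ball lies in the cone. Thus short
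secants of $W$ approach $E^F_{\le i}$ uniformly. By invariance of domain, $W$ is
locally a $C^1$ graph tangent to $E^F_{\le i}$.

The two foliations are invariant and uniformly transverse in the unstable leaves,
and $L^{-n}$ contracts these leaves. Hence their local product structure is global.
\end{proof}

\subsection{Coordinates and the inductive step}\label{coordinates}
We prove the following statement by induction on $i=1,\dots,k+1$.

\vskip.2cm
\noindent $(\mathrm H_i)$ \ {\it $W^f_{\ge i}=W^g_{\ge i}$, and $h$ is $C^1$ along the
leaves $x+E_{<i}$, where its derivative is a H\"older isomorphism
$E^f_{<i}\to E^g_{<i}$.}
\vskip.2cm

The statement $(\mathrm H_1)$ is trivial. From now on we fix $i\le k$ and assume
$(\mathrm H_i)$. We call the sets $x+E_{<i}$ {\em weak leaves}. They have the same
$C^1$ structure for $f$ and $g$, and we always use this structure on them.

For $t\in E_{\ge i}$ let $\Phi_tx$ be the intersection point of $W^F_{\ge i}(x)$
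and $x+t+E_{<i}$. Then $\Phi$ is an action of the group $E_{\ge i}$ on $\T^d$, the
same for $f$ and $g$, and
\[
 \Phi_tx=x+t+w(x,t)\quad\text{with }w(x,t)\in E_{<i},\qquad
 L\circ\Phi_t=\Phi_{Lt}\circ L .
\]
The strong unstable plaques of $f$ depend H\"older continuously on the base point,
so $\Phi$ is H\"older for bounded $t$. Weak leaves are $C^1$ graphs over the
coordinates $\cH^1_x,\dots,\cH_x^{i-1}$, and $\Phi_t$ preserves these coordinates.
Hence $\Phi_t$ is a $C^1$ diffeomorphism between weak leaves.

Let $D$ be a cocycle and let $V\subset E_{\ge i}$ be an $L$-invariant subspace. A
{\em $D$-valued increment on $V$} is a family of vectors $Y(x,t)$ in the fiber of
$D$ at $x$, defined for $t\in V$ and locally $\theta$-H\"older in $(x,t)$, such that
\begin{equation}\label{increment}
\begin{aligned}
 Y(Lx,Lt)&=D_xY(x,t),\\
 Y(x,t+t')&=Y(x,t)+H^u_{\Phi_tx,\,x}\,Y(\Phi_tx,t').
\end{aligned}
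\end{equation}
With $\e'=\e/\log\rho$, the first identity gives for $t\in V\cap E_i$
\begin{equation}\label{growth}
 |Y(x,t)|\le C\max\{|t|^{1-\e'},|t|^{1+\e'}\}.
\end{equation}
We say that a section $\psi$ of $D$ is {\em $C^1$ along weak leaves} if the maps
$y\mapsto H^u_{yx}\psi(y)$ are $C^1$ on $x+E_{<i}$ and their derivatives
$\partial\psi(x)$ at $y=x$ depend continuously on $x\in\T^d$.

Using the normal forms of $F$ we define
\[
 X^F(x,t)=\cH^i_x(\Phi_tx)\in E^F_i(x),\qquad t\in E_{\ge i}.
\]

\begin{lemma}\label{X}
$X^f$ and $X^g$ are increments on $E_{\ge i}$ with values in $A$ and $B$
respectively. The sections $X^F(\cdot,t)$ are $C^1$ along weak leaves. The map
$X^F(x,\cdot)$ is a bijection from $E_i$ onto $E^F_i(x)$, and $X^F(x,t)=0$ if and
only if $\Phi_tx\in W^F_{>i}(x)$.
\end{lemma}

\begin{proof}
The first identity in \eqref{increment} follows from the triangular form of $F$.
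For $y\in x+E^u$ we have $\cH^i_y=M_{xy}\cH^i_x$ plus a polynomial in the lower
coordinates, which is constant on the leaves of $W^F_{\ge i}$. The linear maps
$M_{xy}$ have the three properties that characterize $H^u_{xy}$. Hence
\[
 H^u_{yx}X^F(y,t)=\cH^i_x(\Phi_ty)-\cH^i_x(y).
\]
This gives the second identity in \eqref{increment} and the $C^1$ regularity along
weak leaves. The last two claims follow from Proposition \ref{weakprop}.

To see that $X^F$ is H\"older, replace $\cH^i_z$ at $z=L^{-n}x$ by the $E^F_i(z)$
component of $\exp_z^{-1}$, evaluate it at $L^{-n}\Phi_tx$, and apply $DF^n$.
Since $\cH_z$ and $\exp_z^{-1}$ agree to the first order, the result differs from
$X^F(x,t)$ by $O(\rho^{-n}e^{3\e n})$. Its H\"older norm in $(x,t)$ is
$O(e^{n/c})$.
\end{proof}

\begin{proposition}\label{step}
There is an isomorphism of cocycles $\Theta:A\to B$ such that
$X^g(x,t)=\Theta_xX^f(x,t)$ for all $x\in\T^d$ and $t\in E_{\ge i}$.
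\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{step}]
Since $X^f$ and $X^g$ have the same zeros, $W^f_{>i}=W^g_{>i}$. The set
$\{\Phi_tx:t\in E_i\}$ is the transverse intersection of $x+E_{\le i}$ and
$W^F_{\ge i}(x)$. So it is a $C^1$ manifold tangent to $E^F_i$, and $\cH^i_x$ is a
chart on it with derivative $\Id$ at $x$. In these charts $h$ is the linear map
$\Theta_x$. Thus $h$ is $C^1$ along two transverse subfoliations of
$x+E_{\le i}$, and its derivatives along them are H\"older isomorphisms. Nearby
points of $x+E_{\le i}$ are joined by two segments in these subfoliations, of total
length comparable to their distance. Hence $h$ is $C^1$ along $x+E_{\le i}$, and
$(\mathrm H_{i+1})$ holds.

By $(\mathrm H_{k+1})$, the conjugacy is $C^1$ along unstable leaves with
invertible H\"older derivative. The same holds along stable leaves, as we see by
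passing to the inverse maps. Therefore $h$ is a $C^{1+\Hol}$ diffeomorphism.
\end{proof}

\subsection{Composition factors}
We call a nonzero cocycle {\em simple} if it has no nonzero proper subcocycles.
The description of cocycles by homoclinic loops used below goes back to Parry
\cite{P}; see \cite{S} for fiber bunched cocycles and \cite{CL} for the use of
traces in the unitary case.

\begin{proposition}\label{factors}
The Jordan--H\"older theorem and Schur's lemma hold for cocycles, and $A$ and $B$
have the same composition factors, counted with multiplicity.
\end{proposition}

\begin{proof}
Let $\Delta\subset\T^d$ be the dense group of points homoclinic to $0$. For a
cocycle $D$ we regard the fiber at $0$ as a module over the algebra generated by
\[
 Q^{\pm1},\quad\text{where }Q=\hat D_0,\qquad\text{and}\qquad
 R(\gamma)=H^s_{\gamma0}H^u_{0\gamma},\quad\gamma\in\Delta .
\]
If $K$ is a submodule, set $K_\gamma=H^u_{0\gamma}K=H^s_{0\gamma}K$. The local
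product of two nearby points $\gamma,\gamma'\in\Delta$ lies in $\Delta$, so
$K_{\gamma'}$ is the image of $K_\gamma$ under two short holonomies. Hence
$K_\gamma$ is $\theta$-H\"older on $\Delta$ and extends to a subcocycle. Applying
this to graphs, we see that isomorphisms of modules extend to isomorphisms of
cocycles. This proves the first claim.

Now let $D=A\oplus B$, and let $\ell$ be the trace on $A$ minus the trace on $B$.
Let $\cA$ be the linear span of the operators $Q^nR(\gamma)$. We show that $\cA$ is
an algebra on which $\ell$ vanishes. The second claim then follows from the
Brauer--Nesbitt theorem. We use the following remark. A sequence which is a linear
function of $Q^n$ or of $Q^{-n}MQ^n$, for a fixed $M$, satisfies a linear recurrence
whose roots have moduli at least $e^{-2\e}$. If it is $O(e^{-cn})$ as
$n\to\infty$, then it vanishes for all $n\in\Z$.

Let $\gamma,\gamma'\in\Delta$, $\gamma_n=L^{-n}\gamma'$, and $m=[n/2]$. Then
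\[
 R(\gamma+\gamma_n)=R(\gamma_n)\,\Pi_n\,R(\gamma),\qquad
 R(\gamma_n)=Q^{-n}R(\gamma')Q^n,
\]
where $\Pi_n$ is the holonomy around the rectangle with vertices $0$, $\gamma$,
$\gamma+\gamma_n$, $\gamma_n$, whose first side is stable. The image of this
rectangle under $L^m$ has exponentially small sides. So
$Q^m\Pi_nQ^{-m}=\Id+O(e^{-cn})$, and hence $\Pi_n=\Id+O(e^{-cn})$. Thus
$Q^{-n}R(\gamma')Q^nR(\gamma)$ is within $O(e^{-cn})$ of $\cA$. By the remark,
$R(\gamma')R(\gamma)\in\cA$. Since $QR(\gamma)Q^{-1}=R(L\gamma)$, the space $\cA$
is an algebra.

The point $p=\sum_{j\in\Z}L^{jn}\gamma$ is fixed by $L^n$. The orbits of
$L^{-m}p$ and $L^{-m}\gamma$ are $O(e^{-cn})$-close for $n$ steps, and they begin
and end $O(e^{-cn})$-close to $0$. Telescoping, we obtain in a trivialization near $0$
\[
 \hat D^n_{L^{-m}p}=\hat D^n_{L^{-m}\gamma}+O(e^{-cn})
 =Q^{n-m}R(\gamma)Q^m+O(e^{-cn}).
\]
As $h$ matches eigenvalues, \eqref{rates} shows that $A$ and $B$ have equal traces
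at periodic points. Hence $\ell(Q^nR(\gamma))=O(e^{-cn})$, and by the remark
$\ell$ vanishes on $\cA$.
\end{proof}

\subsection{Derivatives of increments}
An increment need not be differentiable in $t$. We show that its distributional
derivatives along $E_i$ nevertheless lie in a space of the same dimension as the
fiber. The norm used in the proof is a simple version of those of Gou\"ezel and
Liverani \cite{GL}.

\begin{proposition}\label{derivative}
Let $S$ be a subquotient of $A$. There is a real vector space $\cV(S)$ of dimension
$\rank S$ with a linear operator $\cL$ for which the following holds. Each
$S$-valued increment $Y$ on an $L$-invariant subspace $V\subset E_i$ defines a
linear map $v\mapsto P^v(Y)$ from $V$ to $\cV(S)$ such that
\begin{enumerate}
\item $\cL P^v(Y)=P^{\rho L^{-1}v}(Y)$;
\item $P^v(Y)=0$ if and only if $Y(x,\cdot)$ vanishes on $\R v$ for all $x$;
\item if $Y'$ is another such increment on $V$ and $P^v(Y)=P^{v'}(Y')$, then
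$\partial_vY(x,\cdot)=\partial_{v'}Y'(x,\cdot)$ as distributions on $V$, for all $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: the operator.} By \eqref{small}, the holonomies of $A$ satisfy
$\|H_{xy}-\Id\|\le o(1)|x-y|^\theta$ locally, where $o(1)\to0$ as $\delta\to0$.
Hence every subcocycle of $A$ is $o(1)$-close to a constant subbundle in $C^\theta$.
Using orthogonal projections we can therefore represent $S$ by a matrix function
$S_x\in GL(r,\R)$, $r=\rank S$. Let $J=\operatorname{Jac}(f|_{E^f_{<i}})$ and
$J_0=|\det L|_{E_{<i}}|$. Then
\[
 a(x)=\rho\,J_0\,J(x)^{-1}S_x^{-1}
\]
is $o(1)$-close in $C^\theta$ to a constant orthogonal matrix $O$.

Let $\beta,\eta\in(0,\theta/2)$ be exponents, to be chosen in Step 2. We consider
families $P=(P_x)_{x\in\T^d}$ of $\R^r$-valued linear functionals on compactly
supported $C^\beta$ functions on $E^u$ such that
$P_{x+z}(\chi)=P_x(\chi(\cdot-z))$ for $z\in E^u$. Let $\B$ be the Banach space of
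those for which
\[
 \|P\|=\sup|P_x(\chi)|+\sup\frac{|P_{x+s}(\chi)-P_x(\chi)|}{|s|^\eta}<\infty .
\]
The suprema are over $x\in\T^d$, $0\ne s\in E^s$, and $\chi$ supported in the unit
ball with $\|\chi\|_{C^\beta}\le1$. A H\"older function $u$ is identified with the
family $\chi\mapsto\int u(x+z)\chi(z)\,dz$. Multiplication by a $C^\theta$ matrix
function, applied to the test function, is an operator on $\B$ with norm bounded by
a constant times its $C^\theta$ norm. Composition with $L$ extends to $\B$ by
$(UP)_x(\chi)=|\det L|_{E^u}|^{-1}P_{Lx}(\chi\circ L^{-1})$. We set $\cL=aU$.

Fix a smooth $\chi_0$ with integral one, supported in the unit ball of $E^u$. The
function $m(x)=P_x(\chi_0)$ is $\eta$-H\"older with norm $O(\|P\|)$. Let $\bar P$
be its mean over $\T^d$. Writing $1=\int\chi_0(\cdot-z)\,dz$ we get
\[
 (U^nP)_x(\chi)=\int_{E^u}P_{L^n(x+z)}\bigl(\chi_0\cdot\chi(z+L^{-n}\cdot)\bigr)\,dz .
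\]
It follows that the second term of $\|U^nP\|$ is $O(e^{-cn}\|P\|)$. Also,
replacing $\chi(z+L^{-n}\cdot)$ by the constant $\chi(z)$ produces an error
$O(e^{-cn}\|P\|)$, and then the integral becomes
$\int\chi(z)\,m(L^n(x+z))\,dz$. We may average it over $x$ in a unit stable ball,
with an error of the same form. Exponential mixing of $L$ for H\"older functions
shows that the result is $\bar P\int\chi+O(e^{-cn}\|P\|)$. Thus
\[
 \|U^nP-\bar P\|=O(e^{-cn}\|P\|),
\]
with constants depending only on $L$, $\beta$, and $\eta$.

Since $(OU)^n=O^nU^n$, there is $\kappa<1$ such that the resolvent of $OU$ is
bounded on the circle of radius $\kappa$, uniformly in $O$, and the spectral
subspace outside this circle has dimension $r$. For small $\delta$ the same is true
for $\cL$. We define $\cV(S)$ as this spectral subspace of $\cL$.

\vskip.1cm
{\em Step 2: the derivatives.} On the leaf $x+E^u$ let $\mu$ be the integral over
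$t\in E_{\ge i}$ of the Riemannian volumes of the weak leaves $x+t+E_{<i}$, taken
in the phase space of $f$. Then $U\mu=(J/J_0)\mu$. For $v\in V$ we define
\begin{equation}\label{Pv}
 P^v(Y)_x(\chi)=\lim_{\tau\to0}\frac1\tau\int\chi(z)\,Y(x+z,\tau v)\,d\mu(x+z).
\end{equation}

To study this limit we introduce coordinates on $x+E^u$. In the phase space of $f$
the weak leaf of $x$ is a graph over $E_{<i}$. Let $y\mapsto\zeta_x(y)$ be this
parametrization, with $\zeta_x(0)=x$, and let $\Psi_x(y,t)=\Phi_t\zeta_x(y)$. The
Jacobian of $\Phi_t$ along the weak leaf at $z$ equals
$\prod_{n\ge1}J(L^{-n}\Phi_tz)/J(L^{-n}z)$. Hence $d\mu=j_x(y,t)\,dy\,dt$ with a
positive H\"older density. Fix a complement of $V$ in $E_{\ge i}$, write
$t=t'+t''$ with $t'\in V$ and $t''$ in the complement, and put
\[
 \Xi_x(y,t)=H^u_{zx}\,Y(z,t'),\quad\text{where }z=\Psi_x(y,t'').
\]
By \eqref{increment}, the expression under the limit in \eqref{Pv} equals
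\[
 \int\tilde\chi_x(y,t)\,\frac{\Xi_x(y,t+\tau v)-\Xi_x(y,t)}{\tau}\,dy\,dt,\qquad
 \tilde\chi_x=j_x\;\chi(\Psi_x-x)\;H^u_{x,\Psi_x}.
\]

On bounded sets, $\Psi_x^{\pm1}$, $\Xi_x$, $j_x$, and $H^u_{x,\Psi_x}$ are
$c_0$-H\"older in all their variables, including $x$. This holds in both systems of
coordinates on $x+E^u$, for some $c_0<\theta$ depending only on $L$ and $\alpha$.
We take $\beta=c_0/3$, $\beta'=\beta c_0$, $\eta=c_0\beta'/6$, and require
$\e'\le\beta'/6$. Then $\tilde\chi_x$ is $\beta'$-H\"older in all variables. By
\eqref{growth}, $\Xi_x$ is $(1-\e')$-H\"older along $V$. Young's inequality
\cite{Y} bounds $\int u_1\,du_2$ on an interval by the product of H\"older norms of
$u_1$ and $u_2$ whenever the sum of the exponents exceeds one. Applying it on the
lines parallel to $v$, we see that the limit \eqref{Pv} exists, is bounded by
$C\|\chi\|_{C^\beta}$, and equals the value of the distribution
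$\partial_v\Xi_x$ on $\tilde\chi_x$. In particular, it is linear in $v$.

By interpolation, for nearby $x$ and $x'$ the $C^{\beta'/2}$ norm of
$\tilde\chi_x-\tilde\chi_{x'}$ and the $C^{1-\beta'/3}$ norm of $\Xi_x-\Xi_{x'}$
along $V$ are at most $C|x-x'|^\eta$. Another application of Young's inequality
shows that $P^v(Y)\in\B$.

From \eqref{increment} and \eqref{Pv} we get $UP^{Lv}(Y)=(J/J_0)\,S\,P^v(Y)$, which
is (1). Since $\rho L^{-1}$ is an isometry of $V$, it follows that
$P^v(Y)\in\cV(S)$. Every smooth compactly supported function of $(y,t)$, times the
identity matrix, is of the form $\tilde\chi_x$ for a matrix-valued $\chi$ of class
$C^\beta$. Hence the assumption in (3) gives
$\partial_v\Xi_x=\partial_{v'}\Xi'_x$ as distributions. These functions are
continuous, so the identity restricts to the slice $y=0$, $t''=0$. This proves (3).
Finally, (2) follows from \eqref{Pv} and from (3) with $Y'=0$.
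\end{proof}

\subsection{Parallel sections}
The next proposition rests on the divergence of nearby $\Phi$-orbits along weak
leaves. Arguments of this type originate in the work of Ratner \cite{R}, and were
applied to strong foliations in \cite{ACW}.

\begin{proposition}\label{parallel}
Let $D$ be a cocycle and let $Y$ be a $D$-valued increment on $E_{\ge i}$ such that
each $Y(\cdot,t)$ is $C^1$ along weak leaves. Suppose that $Y$ vanishes on a nonzero
$L$-invariant subspace $V\subset E_i$. Then $Y(x,t)=\Lambda_xt$, where the maps
$\Lambda_x$ are linear and $\theta$-H\"older in $x$, and their kernel does not
depend on $x$.
\end{proposition}

\begin{proof}
Let $\cP$ be the space of $\theta$-H\"older sections $\psi$ of $D$ which are $C^1$
along weak leaves and satisfy
\[
 \psi(\Phi_tx)=H^u_{x,\Phi_tx}\psi(x)\qquad\text{for all }x\in\T^d,\ t\in V.
\]
Expanding $Y(x,t+t')$ by \eqref{increment} in two ways, with $t\in V$, we see that
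$Y(\cdot,t')\in\cP$ for all $t'$. The formula $T\psi(x)=\hat D_x^{-1}\psi(Lx)$
defines an automorphism of $\cP$. Our main goal is to show that a section in $\cP$
which vanishes at one point vanishes identically.

\vskip.1cm
{\em Step 1: a shearing estimate.} For $\psi\in\cP$, $z\in\T^d$, and $s$ in a
bounded subset of $E^s$ we have
\[
 |T^n\psi(z+s)-H^s_{z,z+s}T^n\psi(z)|\le Ce^{\e n}|L^ns|^\theta\le Ce^{-cn}.
\]
Given $y\in\T^d$, $t\in V$, and $s\in E^s$, put $x=\Phi_{-t}y$ and
\[
 y_\sigma=\Phi_t(x+\sigma s)-\sigma s,\qquad0\le\sigma\le1 .
\]
This is a path in the weak leaf of $y$ with $y_0=y$. Let $\Pi_\sigma$ be the
composition of the holonomies along the four legs
\[
 y\;\to\;x\;\to\;x+\sigma s\;\to\;y_\sigma+\sigma s\;\to\;y_\sigma .
\]
The section $T^n\psi$ is parallel along the first and third legs, and the other two
legs are stable. Hence, uniformly in $\sigma$,
\begin{equation}\label{shear}
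 |T^n\psi(y_\sigma)-\Pi_\sigma T^n\psi(y)|\le Ce^{-cn}.
\end{equation}
In Steps 2 and 3 we improve this to
\begin{equation}\label{exact}
 \psi(y_1)=\Pi_1\psi(y)\qquad\text{for all }\psi\in\cP,\ y\in\T^d,\ t\in V,\ s\in E^s.
\end{equation}

{\em Step 2: local structure of $\cP$.} Let $\cP(z)=\{\psi(z):\psi\in\cP\}$. The
set $\Omega_0$ where $\dim\cP(z)$ is maximal is open and invariant. Near a point of
$\Omega_0$ we choose $e_1,\dots,e_r\in\cP$ which form a basis of $\cP(z)$, and write
each $\psi\in\cP$ as $\sum_ju^\psi_je_j$. The coefficients are $C^1$ along weak
leaves, and their derivatives are continuous in $z$. The subspace
\[
 N(z)=\bigcap_{\psi,\,j}\ker du^\psi_j(z)
     =\bigcap_{\psi(z)=0}\ker\partial\psi(z)\;\subset\;E^f_{<i}(z)
\]
does not depend on the basis and is $Df$-invariant. The set
$\Omega\subset\Omega_0$ where its dimension is minimal is nonempty, open, and
invariant, and hence dense. By continuity, it suffices to prove \eqref{exact} for
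periodic $y\in\Omega$.

Let $y\in\Omega$ have period $q$, and let $l$ be the codimension of $N(y)$ in
$E^f_{<i}(y)$. Choose $\psi_1,\dots,\psi_l\in\cP$ vanishing at $y$, and one
coefficient of each, so that these $l$ functions have independent differentials at
$y$. They form a map $u$ to $\R^l$ with $u(y)=0$. On a small neighborhood
$\mathcal O\subset\Omega$ of $y$ in its weak leaf, $u$ is a submersion with
connected fibers, $\ker du=N$, and
\begin{equation}\label{lower}
 |u(z)|\le C\max_b|\psi_b(z)| .
\end{equation}
All the functions $u^\psi_j$ are constant on the fibers of $u$. So for
$z,z'\in\mathcal O$ with $u(z)=u(z')$ we have
\begin{equation}\label{I}
 \psi(z')=I_{zz'}\psi(z)\qquad\text{for all }\psi\in\cP,
\end{equation}
where $I_{zz'}$ is the uniformly bounded linear map taking $e_j(z)$ to $e_j(z')$.

\vskip.1cm
{\em Step 3: proof of \eqref{exact}.} Replacing $(s,t)$ by $(L^{-q}s,L^{-q}t)$
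replaces the path $y_\sigma$ by its image under $L^{-q}$ and gives an equivalent
statement \eqref{exact}. So we may assume that the path lies in $\mathcal O$. In
this step $n\to\infty$ through multiples of $q$.

We claim that $u(y_\sigma)=0$ for all $\sigma$. Suppose that this is false. Take a
small closed ball $K\subset\R^l$ centered at $0$ and a $C^1$ section
$\iota:K\to\mathcal O$ of $u$ with $\iota(0)=y$. For large $n$ the map
$\varphi_n=u\circ L^{-n}\circ\iota$ is defined on $K$. It is a local diffeomorphism
since $N$ is invariant, so $\partial\varphi_n(K)\subset\varphi_n(\partial K)$. The
sets $\varphi_n(K)$ contain $0$ and shrink to it. Hence the nonconstant path
$u(y_\sigma)$ crosses their boundaries, and there are $z_n\in\iota(\partial K)$ and
$\sigma_n$ with $u(L^{-n}z_n)=u(y_{\sigma_n})$. As $T^n\psi_b(y)=0$, we obtain from
\eqref{I} and \eqref{shear}
\[
 |\psi_b(z_n)|\le Ce^{\e n}|T^n\psi_b(L^{-n}z_n)|
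 \le Ce^{\e n}|T^n\psi_b(y_{\sigma_n})|\le Ce^{(\e-c)n}\to0 .
\]
This contradicts \eqref{lower}, since $|u(z_n)|$ is the radius of $K$.

Thus \eqref{I} applies to $z=y$ and $z'=y_1$. Using \eqref{shear} for
$e_1,\dots,e_r$ we get
\[
 |(I_{yy_1}-\Pi_1)(\hat D^n_y)^{-1}e_j(y)|\le Ce^{-cn}.
\]
The map $\hat D^n_y$ preserves $\cP(y)$ and has norm at most $Ce^{\e n}$. Therefore
$I_{yy_1}=\Pi_1$ on $\cP(y)$, and \eqref{exact} follows.

\vskip.1cm
{\em Step 4: conclusion.} Let $Z$ be the zero set of some $\psi\in\cP$. If
$x\in Z$, $t\in V$, and $s\in E^s$, then $\Phi_tx\in Z$, and so by \eqref{exact}
\[
 \Phi_t(x+s)-s=x+t+w(x+s,t)\in Z .
\]
Since $x+E^s$ is dense, $Z$ is invariant under the translations by all vectors
$t+w(x',t)$ with $x'\in\T^d$ and $t\in V$. These form a connected $L$-invariant
subset of $\T^d$ which contains $0$ and is not a point. The closed semigroup that
they generate is a nontrivial invariant subtorus, so it is $\T^d$. Hence $Z$ is
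either empty or all of $\T^d$.

Consequently, evaluation at any point is injective on $\cP$, and $\cP$ is
finite-dimensional. Then
$\|T^n\psi\|_{C^\theta}\le C|T^n\psi(0)|\le Ce^{\e n}$. For $y\in x+E^u$ this gives
\[
 |\psi(y)-H^u_{xy}\psi(x)|\le Ce^{\e n}\,\|T^n\psi\|_{C^\theta}\,|L^{-n}(y-x)|^\theta\to0 .
\]
So the sections in $\cP$ are invariant under all unstable holonomies. Now
\eqref{increment} shows that $t\mapsto Y(\cdot,t)$ is a continuous additive map
from $E_{\ge i}$ to $\cP$. It is therefore linear, and its kernel is the kernel of
$Y(x,\cdot)$ for every $x$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}\label{combine}
We regard each $L$-invariant subspace of $E_i$ as a constant cocycle. We regard it
also as a module with the operator $\rho L^{-1}$, and $\cV(S)$ as a module with the
operator $\cL$. Since $L$ has simple eigenvalues, distinct invariant subspaces of
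$E_i$ are not isomorphic.

\vskip.1cm
{\em Step 1: the factors are distinct.} Let $0=A_0\subset\dots\subset A_l=A$ be a
composition series with factors $S_j=A_j/A_{j-1}$. Let $V_j$ be the set of
$v\in E_i$ such that $X^f(x,\cdot)$ maps $\R v$ into $A_j$ for all $x$. By
\eqref{increment}, $V_j$ is an $L$-invariant subspace. By Lemma \ref{X}, $V_0=0$
and $V_l=E_i$. The restriction of $X^f$ to $V_j$ projects to an $S_j$-valued
increment, so Proposition \ref{derivative} gives an embedding of modules
$V_j/V_{j-1}\to\cV(S_j)$. Since
\[
 \sum_j\dim V_j/V_{j-1}=\dim E_i=\sum_j\rank S_j=\sum_j\dim\cV(S_j),
\]
all these embeddings are isomorphisms. In particular, each $\cV(S_j)$ has simple
spectrum. No two of the factors are isomorphic, for otherwise we could identify
them and conclude that two of the modules $V_j/V_{j-1}$ are isomorphic.

By Proposition \ref{factors}, the factors of a composition series $(B_j)$ of $B$
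can be identified with the $S_j$, taken in some order. The same argument then
applies to $X^g$ and gives subspaces $V'_j\subset E_i$.

\vskip.1cm
{\em Step 2: the coordinates agree on each factor.} Fix a factor
$S=A_j/A_{j-1}=B_{j'}/B_{j'-1}$. Let $V\subset E_i$ be a minimal nonzero invariant
subspace which is isomorphic to a submodule of $\cV(S)$. Then $V\subset V_j\cap V'_{j'}$,
and $V$ meets $V_{j-1}$ and $V'_{j'-1}$ trivially. Let $Y^f$ and $Y^g$ be the
$S$-valued increments on $V$ induced by $X^f$ and $X^g$. We claim that
\begin{equation}\label{agree}
 Y^g=\Theta^SY^f\quad\text{for some automorphism }\Theta^S\text{ of }S .
\end{equation}
The maps $v\mapsto P^v(Y^f)$ and $v\mapsto P^v(Y^g)$ are embeddings of $V$ into a
module with simple spectrum. Hence $P^v(Y^g)=P^{\Gamma v}(Y^f)$ for some
$\Gamma\in GL(V)$ commuting with $L$, and so
\[
 \partial_vY^g(x,\cdot)=\partial_{\Gamma v}Y^f(x,\cdot)\qquad\text{for all }v\in V.
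\]
If $\Gamma$ is a real scalar, then $Y^g=\Gamma Y^f$, as both vanish at $t=0$.

Otherwise we can identify $V$ with $\C$ so that $\Gamma$ is multiplication by a
non-real number. The symmetry of the second derivatives of $Y^g(x,\cdot)$ gives
\[
 (\partial_{v'}\partial_{\Gamma v}-\partial_v\partial_{\Gamma v'})\,Y^f(x,\cdot)=0 .
\]
For $v=1$ and $v'=\sqrt{-1}$ this operator is a nonzero multiple of the Laplacian.
So $Y^f(x,\cdot)$ is harmonic. By \eqref{growth} it is linear, and then so is
$Y^g(x,\cdot)$. Thus $Y^f$ and $Y^g$ define nonzero morphisms $\Lambda^f$ and
$\Lambda^g$ from the simple constant cocycle $V$ to $S$. They are isomorphisms by
Schur's lemma, and \eqref{agree} holds with $\Theta^S=\Lambda^g(\Lambda^f)^{-1}$.

\vskip.1cm
{\em Step 3: the factors fit together.} Let $X=(X^f,X^g)$, and let
$G\subset A\oplus B$ be the smallest subcocycle containing all values of $X$. By
Lemma \ref{X}, $G$ projects onto both $A$ and $B$. We will show that each $S$ occurs
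at most once among the composition factors of $G$. Then $\rank G\le\rank A$, so $G$
is the graph of the required isomorphism $\Theta$.

Suppose that $S$ occurs twice in $G$. In the notation of Step 2, let
$G_S\subset A_j\oplus B_{j'}$ be the preimage of the graph of $\Theta^S$ in
$S\oplus S$. Its composition factors are $S$ and those of $A_{j-1}$ and $B_{j'-1}$.
By Step 1, $S$ occurs in $G_S$ only once. Therefore $S$ is a factor of
\[
 D=G/(G\cap G_S).
\]
The projection $Y$ of $X$ to $D$ is an increment on $E_{\ge i}$ which is $C^1$
along weak leaves. By \eqref{agree} it vanishes on $V$. Proposition \ref{parallel}
now gives $Y(x,t)=\Lambda_xt$ with a constant kernel $K\supset V$, and
$\Lambda_{Lx}L=D_x\Lambda_x$. The image of $\Lambda$ is a subcocycle containing
the values of $Y$, so it equals $D$ by the minimality of $G$. Thus $D$ is
isomorphic to the constant cocycle $E_{\ge i}/K$, and the growth rate of $D$ forces
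$E_{>i}\subset K$.

It follows that there is an isomorphism of cocycles $\Lambda':V'\to S$, where
$V'\subset E_i$ is a minimal invariant subspace with $V'\cap K=0$. In particular,
$V'\ne V$. The map $(x,t)\mapsto\Lambda'_xt$ is an $S$-valued increment on $V'$, so
by Proposition \ref{derivative} the module $V'$ embeds into $\cV(S)$. As
$\dim V'=\rank S$, this embedding is onto. But $V$ also embeds into $\cV(S)$, and
$V$ and $V'$ have no common eigenvalues. This contradiction completes the proof of
Proposition \ref{step}, and hence of Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{iff}}
A $C^1$ conjugacy $h$ between maps near $L$ matches eigenvalues as soon as it is a
diffeomorphism. It is one: the set where $Dh$ is singular is closed and invariant,
it is proper since $h$ is onto, and the Jacobian of $h$ solves a cohomological
equation with H\"older right-hand side on its complement. By the Liv\v sic theorem
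this Jacobian is then bounded away from zero along a dense orbit, and hence
everywhere. So (1) implies (2) by Theorem \ref{main} with $\alpha=1$.

For the converse we use the construction of de la Llave \cite{L1,L2}. Let $L$ be
reducible. Among the irreducible factors of its characteristic polynomial we choose
one whose largest root $\lambda$ has the smallest modulus; note that $|\lambda|>1$.
Let $V$ be a rational invariant subspace with this factor as its characteristic
polynomial, and let $v\in V\otimes\C$ be an eigenvector for $\lambda$. The transpose
$L^*$ has spectral radius at least $|\lambda|$ on the annihilator of $V$. So the
annihilator contains an integer vector $m$ with
$\limsup_n|\lambda|^{-n}|L^{*n}m|>0$. For small $\tau\ne0$ let
\[
 g(x)=Lx+\tau\operatorname{Re}\bigl(e^{2\pi\sqrt{-1}\,\langle m,x\rangle}v\bigr).
\]
The derivative $Dg$ preserves $V$ and agrees with $L$ on $V$ and on $\R^d/V$. Hence
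the conjugacy from $L$ to $g$ matches eigenvalues. This conjugacy is
\[
 h(x)=x-\tau\operatorname{Re}\sum_{n\ge0}\lambda^{-n-1}
 e^{2\pi\sqrt{-1}\,\langle L^{*n}m,x\rangle}v .
\]
The Fourier coefficients of $Dh$ do not tend to zero, so $h$ is not $C^1$. Thus (2)
fails. \qed

\begin{thebibliography}{KS26}

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson. Minimality of strong
foliations of Anosov and partially hyperbolic diffeomorphisms. Preprint, 2025.

\bibitem[CL]{CL} M. Ceki\'c, T. Lefeuvre. The holonomy inverse problem.
J. Eur. Math. Soc. (2025).

\bibitem[DG]{DG} J. DeWitt, A. Gogolev. Dominated splitting from constant periodic
data and global rigidity of Anosov automorphisms. Geom. Funct. Anal. 34 (2024).

\bibitem[G]{G} A. Gogolev. Smooth conjugacy of Anosov diffeomorphisms on
higher-dimensional tori. J. Mod. Dyn. 2 (2008).

\bibitem[GG]{GG} A. Gogolev, M. Guysinsky. $C^1$-differentiable conjugacy of Anosov
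diffeomorphisms on three dimensional torus. Discrete Contin. Dyn. Syst. 22 (2008).

\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya. Local rigidity for Anosov
automorphisms. Math. Res. Lett. 18 (2011).

\bibitem[GLe]{GLe} A. Gogolev, M. Leguil. Deformation and perturbative rigidity near
de la Llave examples. arXiv:2601.08593.

\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz. Smooth rigidity for very
non-algebraic Anosov diffeomorphisms of codimension one. Israel J. Math.

\bibitem[GL]{GL} S. Gou\"ezel, C. Liverani. Banach spaces adapted to Anosov systems.
Ergodic Theory Dynam. Systems 26 (2006).

\bibitem[GK]{GK} M. Guysinsky, A. Katok. Normal forms and invariant geometric
structures for dynamical systems with invariant contracting foliations.
Math. Res. Lett. 5 (1998).

\bibitem[K1]{K1} B. Kalinin. Liv\v sic theorem for matrix cocycles.
Ann. of Math. 173 (2011).

\bibitem[K2]{K2} B. Kalinin. Non-stationary normal forms for contracting extensions.
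In {\it A Vision for Dynamics in the 21st Century}, Cambridge Univ. Press, 2024.

\bibitem[KS09]{KS09} B. Kalinin, V. Sadovskaya. On Anosov diffeomorphisms with
asymptotically conformal periodic data. Ergodic Theory Dynam. Systems 29 (2009).

\bibitem[KS13]{KS13} B. Kalinin, V. Sadovskaya. Cocycles with one exponent over
partially hyperbolic systems. Geom. Dedicata 167 (2013).

\bibitem[KS16]{KS16} B. Kalinin, V. Sadovskaya. Normal forms on contracting
foliations: smoothness and homogeneous structure. Geom. Dedicata 183 (2016).

\bibitem[KS26]{KS26} B. Kalinin, V. Sadovskaya. Periodic data rigidity for cocycles
and hyperbolic automorphisms. arXiv:2604.13401.

\bibitem[L1]{L1} R. de la Llave. Smooth conjugacy and S-R-B measures for uniformly
and non-uniformly hyperbolic systems. Comm. Math. Phys. 150 (1992).

\bibitem[L2]{L2} R. de la Llave. Rigidity of higher-dimensional conformal Anosov
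systems. Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[MP]{MP} J. Marshall Reber, S. Pavez-Molina. Local smooth rigidity of Anosov
diffeomorphisms in $\T^3$. arXiv:2603.29155.

\bibitem[P]{P} W. Parry. The Liv\v sic periodic point theorem for non-abelian
cocycles. Ergodic Theory Dynam. Systems 19 (1999).

\bibitem[R]{R} M. Ratner. Horocycle flows, joinings and rigidity of products.
Ann. of Math. 118 (1983).

\bibitem[S]{S} V. Sadovskaya. Cohomology of fiber bunched cocycles over hyperbolic
systems. Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[W]{W} Z. J. Wang. Global periodic-data rigidity for irreducible toral
automorphisms. arXiv:2606.29603.

\bibitem[Y]{Y} L. C. Young. An inequality of the H\"older type, connected with
Stieltjes integration. Acta Math. 67 (1936).

\end{thebibliography}

\end{document}
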